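\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}{Remark}
\newtheorem{Assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\ls}{\lesssim}
\newcommand{\El}{\mathcal{L}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Ve}{\mathcal{V}}
\newcommand{\Vs}{\mathsf{V}}
\newcommand{\nb}{\mathbf{n}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}

\title{Dynamics of curved interfaces in dissipative systems\\ with a spectrally stable planar front}
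\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove sharp-interface limits for dissipative systems that need not have a comparison principle, a gradient structure, or any smoothing. The class contains reaction-diffusion systems, damped-driven nonlinear Schr\"odinger (NLS) equations, and damped wave equations. If the system has a spectrally stable standing planar front, then in every dimension a large interface moves by forced mean curvature flow for as long as this flow is smooth. Its position is determined up to an error much smaller than its width. At the threshold of transverse instability, and under a reflection symmetry, we prove convergence to a fourth-order flow on a longer time scale. We verify the hypotheses in several models. In particular, we justify motion both by and against curvature for domain walls of the parametrically driven NLS. The proof is a renormalization group argument whose modulation parameter is a hypersurface.
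\end{abstract}

\section{Introduction}
This paper concerns interfaces in the semilinear system
\begin{align}\label{eq:main}
 u_t = D\Delta u + f^\eps(u), \qquad x\in \T^n_\eps:=\R^n/(\eps^{-1}\Z^n), \qquad u(0)=u_0,
\end{align}
where $n\geq2$, $u(x,t)\in\R^N$, and $\eps>0$ is small. The nonlinearity is smooth in $(u,\eps)$, with Taylor expansion $f^\eps=f+\eps g_1+\eps^2g_2+\cdots$. The real matrix $D$ may be positive, singular, or skew-symmetric. Suppose that for $\eps=0$ the system has a standing planar front $U(x_1)$. We consider the following problem.

\emph{Let $U$ be spectrally stable, and let $u_0$ be close to a copy of $U$ bent along a closed hypersurface of size $1/\eps$. Does the solution keep this shape while the hypersurface travels a distance comparable to its size, and which law governs the motion?}

Formal asymptotics have long predicted motion by mean curvature~\cite{Kuramoto,RSK}. For the Allen-Cahn equation this is a theorem~\cite{Chen92,dMS,ESS,Ilmanen}. The known proofs for systems use additional structure. Competition models are treated by comparison~\cite{EY}. FitzHugh-Nagumo systems with a slow inhibitor are treated as perturbations of the scalar equation~\cite{AHM}. Gradient systems are treated by energy methods or by a lower bound for a self-adjoint linearization~\cite{BS,Chen94,FM,Moser}. For the damped wave equation, convergence is known when the damping is strong enough to restore a comparison principle~\cite{HN}, and for radial solutions~\cite{FLM}.

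For general parabolic systems, spectral stability of $U$ implies stability of the \emph{flat} interface. This was shown by Kapitula~\cite{Kapitula} for localized perturbations, and recently by de Rijk and van Winden~\cite{dRvW} for nonlocalized ones. To our knowledge, the problem above has remained open for general systems, already in the parabolic case.

The first part of our result settles it. Let $\Gamma_\tau\subset\T^n:=\R^n/\Z^n$ be a smooth solution of
\begin{align}\label{eq:MCF}
 V=\mu-\alpha\kappa .
\end{align}
Here $V$ is the normal velocity, $\kappa=\tr B$ is the mean curvature, and $B$ is the shape operator. The constants $\mu$ and $\alpha>0$ are computed from $U$. We show that the solution of~\eqref{eq:main} is uniformly close to a front located along $\eps^{-1}\Gamma_{\eps^2t}$, after a bounded shift that we identify.

The second part concerns systems tuned to the point where the coefficient of $\kappa$ changes sign. For symmetric fronts, formal calculations~\cite{GCOS,PR} predict a fourth-order law, which in $n$ dimensions reads
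\begin{align}\label{eq:four}
 V=\alpha\Delta_\Gamma\kappa+\mu_0+\mu_1\kappa+c_1\kappa^3+c_2\kappa|B|^2+c_3\tr B^3 .
\end{align}
For $\mu_1>0$ it describes motion against curvature. Rigorous results on flows of this kind are available for particular gradient systems~\cite{CP,FL}. We justify~\eqref{eq:four} on the time scale $\eps^{-4}$ without any variational structure.

Our method comes from Bengel's work~\cite{Bengel} on a damped-driven NLS with a small heterogeneous transport term. That term loses a derivative which the linear flow does not recover. Bengel keeps it inside the generator and obtains decay estimates, uniform in the parameters, from the Gearhart-Pr\"uss theorem. He then applies the renormalization group method of Promislow~\cite{Promislow}: freeze the linearization on a time window, let the stable part decay, and update the position of the wave. He also uses parity to remove quadratic terms. We follow this plan with a hypersurface in place of the position. The term that loses derivatives is now $D$ times the Laplacian along the interface. It stays in the generator, and the estimates are uniform in the transverse wavenumber.

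Two new difficulties arise. First, there is no spectral gap, and the update is a function on the interface. We show that after a window of length $T$ this function is smooth on the length scale $T^{1/2}$, or $T^{1/4}$ for~\eqref{eq:four}. The parabolic smoothing of the \emph{limiting} flow then allows us to sum the updates, and replaces the comparison principle. Second, the linearization can be frozen only locally in space, which calls for estimates in $L^\infty$. These lose derivatives for Schr\"odinger and wave equations. We recover them by interpolation against a high Sobolev norm, and choose $T$ to be a small power of $1/\eps$ to pay for it.

\subsection{Physical background of the problem}
In a wide-aperture optical cavity, domain walls separate regions in which the light field takes different homogeneous values. The standard models are damped-driven NLS equations, such as the Lugiato-Lefever equation and the parametrically driven NLS~\cite{BWZ}. Spatial coupling is due to diffraction, so $D$ is skew-symmetric. Depending on the detuning, domains either shrink or grow into labyrinths~\cite{GCOS}. For the parametrically driven NLS, Promislow and Ramadan~\cite{PR} analyzed the spectrum of the flat wall and derived both laws of motion by matched asymptotics. Fronts in activator-inhibitor media~\cite{HM} and in media with inertia~\cite{FLM} lead to the same question.

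\subsection{Set-up, spectral assumption, and the main result}
We write $a\ls b$ if $a\leq Cb$ with $C$ independent of $\eps$, of time, and of the index $k$ of the time window. The letter $\theta$ denotes positive constants. The norm $\|\cdot\|_{C^j}$ is the sum of the supremum norms of the derivatives up to order $j$. A \emph{profile} is a smooth function $w\colon\R\to\R^N$ with limits $w_\pm$ at $\pm\infty$, such that $w-w_\pm$ and each of its derivatives decay exponentially there. It is \emph{localized} if $w_\pm=0$.

\begin{Assumption}\label{A1}
The system belongs to one of the following classes, where $\gamma>0$.
\begin{itemize}
\item[(P)] $u=(u_1,u_2)$ and $D=\operatorname{diag}(D_1,0)$, where $D_1+D_1^\top>0$ and $\partial_{u_2}f_2+(\partial_{u_2}f_2)^\top<0$. The non-diffusing block $u_2$ may be absent, and then $f$ is arbitrary.
\item[(S)] $D$ is skew-symmetric and invertible, and $f(u)=-D\nabla W(u)-\gamma u$ for a smooth real $W$.
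\item[(W)] The system is $\partial_t^2u_1+\gamma\partial_tu_1=\Delta u_1+F^\eps(u_1)$, written for $u=(u_1,\partial_tu_1)$.
\end{itemize}
\end{Assumption}

Set $\Ha^m=H^m$ in cases (P) and (S), and $\Ha^m=H^{m+1}\times H^m$ in case (W). The norm is $\|\cdot\|_m$. By standard semilinear theory, smooth data give a smooth solution of~\eqref{eq:main}, which continues as long as $\|u\|_m$ is bounded for one $m>n/2$.

\begin{Assumption}\label{A2}
There is a nonconstant profile $U$, with limits $u_\pm$, such that $DU''+f(U)=0$. The operators
$$L(\xi)=D(\partial_\zeta^2-|\xi|^2)+f'(U),\qquad \xi\in\R^{n-1},$$
on $\Ha^1(\R)$ with maximal domain have the following properties, where $L:=L(0)$.
\begin{itemize}
\item[(i)] Spectral stability: $\sigma(L(\xi))\subset\{\Re\lambda<0\}$ for $\xi\neq0$, and $\sigma(L)\subset\{\Re\lambda<0\}\cup\{0\}$.
\item[(ii)] Nondegeneracy: $0$ is an isolated, algebraically simple eigenvalue of $L$. We write its spectral projection as $v\mapsto\langle\psi,v\rangle U'$.
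\end{itemize}
\end{Assumption}

Let $\lambda(\xi)=-\langle\psi,DU'\rangle|\xi|^2+O(|\xi|^4)$ be the continuation of this eigenvalue. We call the front \emph{symmetric} if there is a linear involution $\mathsf R$ with
\begin{align}\label{eq:sym}
 \mathsf RD=D\mathsf R,\qquad f^{-\eps}(\mathsf Ru)=\mathsf Rf^\eps(u),\qquad \mathsf RU(-\zeta)=U(\zeta).
\end{align}

\begin{Assumption}\label{A3}
For some $s\in\{1,2\}$ and $\alpha>0$ we have $\lambda(\xi)=-\alpha|\xi|^{2s}+O(|\xi|^{2s+2})$. If $s=2$, then in addition $g_1=0$ and the front is symmetric.
\end{Assumption}

In~\eqref{eq:MCF} we set $\mu=-\langle\psi,g_1(U)\rangle$. The coefficients of~\eqref{eq:four} are given by~\eqref{eq:V3} below. All hypersurfaces are smooth, compact, embedded boundaries of open sets. We denote by $\nb$ the outer normal, so that $B=\nabla\nb$, and by $d_\Gamma$ the signed distance, which is negative inside. For a small function $\varphi$ on $\Gamma$ we put $\Gamma^\varphi=\{X+\varphi(X)\nb(X):X\in\Gamma\}$.

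\begin{Theorem}\label{thm:main}
Let Assumptions~\ref{A1}--\ref{A3} hold. Let $\Gamma_\tau\subset\T^n$, $\tau\in[0,\tau_*]$, be a smooth solution of~\eqref{eq:MCF} if $s=1$, and of~\eqref{eq:four} if $s=2$. Then there is a smooth function $h(\cdot,\tau)$ on $\Gamma_\tau$, independent of $\eps$ and zero at $\tau=0$, with the following property.

For $0<\nu<\nu_0\leq1$ there is $M\in\mathbb N$, and for every $K>0$ there is $\eps_0>0$, such that the following holds for $\eps\in(0,\eps_0)$. If $u_0\in C^\infty(\T^n_\eps)$ satisfies
$$\big\|u_0-U\big(\eps^{-1}d_{\Gamma_0}(\eps\,\cdot)\big)\big\|_{L^\infty}\leq\eps^{\nu_0},\qquad \|u_0\|_{C^M}\leq K,$$
then the solution of~\eqref{eq:main} exists for $0\leq t\leq\tau_*\eps^{-2s}$, and on this interval
\begin{align}\label{eq:result}
 \big\|u(t)-U\big(\eps^{-1}d_{\Gamma_\tau^{\eps h}}(\eps\,\cdot)\big)\big\|_{L^\infty}\leq\eps^\nu,\qquad \tau=\eps^{2s}t .
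\end{align}
If the front is symmetric, then $h=0$.
\end{Theorem}

\begin{Remark}
In the variable $X=\eps x$, the solution converges to $u_-$ inside $\Gamma_\tau$ and to $u_+$ outside. The layer has width $O(\eps)$, and~\eqref{eq:result} locates it up to $O(\eps^{1+\nu})$. For $s=1$ the shift solves
$$\partial_\tau^\circ h=\alpha(\Delta_\Gamma h+|B|^2h)+b_0+b_1\kappa+b_2\kappa^2+b_3|B|^2$$
with constants $b_i$, where $\partial^\circ_\tau$ is the time derivative along normal trajectories.
\end{Remark}

\begin{Remark}
The theorem covers every compact time interval before the first singularity or self-contact of $\Gamma_\tau$. We make no claim beyond that time, nor about the formation of interfaces from general data.
\end{Remark}

\subsection{Organization of paper}
Section~\ref{sec:ex} verifies the assumptions for three models. Section~\ref{sec:lin} treats the linearization about the planar front. Theorem~\ref{thm:main} is proved in Section~\ref{sec:nonlin}. Appendix~\ref{sec:app} contains the damping estimates, the only part of the argument in which the three classes need separate treatment.

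\section{Examples}\label{sec:ex}
After a scaling and a rotation of the phase, the defocusing parametrically driven NLS for $p+\iu q$ reads
\begin{align}\label{eq:PNLS}
 p_t=(-\Delta+p^2+q^2-1+b)q,\qquad q_t=-(-\Delta+p^2+q^2-2)p-2\gamma q,
\end{align}
with $\gamma>0$. It is of class (S), with $W=\frac14(p^2+q^2)^2-p^2+\frac{b-1}2q^2+\gamma pq$. The domain wall $U=(\phi,0)$, $\phi=\sqrt2\tanh$, is symmetric with $\mathsf R=-I$. Put
$$L_+=-\partial_\zeta^2+3\phi^2-2,\qquad L_-=-\partial_\zeta^2+\phi^2-1+b .$$
The ground states satisfy $L_+\phi'=0$ and $L_-\sech=b\sech$.

\begin{Corollary}
Theorem~\ref{thm:main} applies in each of the following cases.
\begin{itemize}
\item[(a)] Equation~\eqref{eq:PNLS} with $b>0$. Here $s=1$ and $\alpha=\|\phi'\|_{L^2}^2/(2\gamma\langle L_-^{-1}\phi',\phi'\rangle_{L^2})$.
\item[(b)] Equation~\eqref{eq:PNLS} with $b=b_*\eps^2$, $b_*\in\R$. Here $s=2$, $\alpha=16/(3\pi^2\gamma)$, $\mu_0=0$ and $\mu_1=-b_*\alpha$. Thus $b_*<0$ gives motion against curvature.
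\item[(c)] The equation $u_{tt}+\gamma u_t=\Delta u-W'(u)$ for any $\gamma>0$, where $W>0$ on $(-1,1)$ and $W=W'=0<W''$ at $\pm1$. Here $s=1$ and $\alpha=1/\gamma$.
\item[(d)] The FitzHugh-Nagumo system $p_t=\Delta p+p-p^3-q$, $q_t=a_1(p-a_2q)$, with $a_2>1$ and $a_1a_2^2>1$. Here $s=1$ and $\alpha=a_1a_2^2/(a_1a_2^2-1)$.
\end{itemize}
\end{Corollary}

\begin{proof}
Consider (a) and (b). In (b), the spectral assumptions refer to $b=0$. With $L_\pm^\xi=L_\pm+|\xi|^2\geq0$ we have
$$L(\xi)(p,q)=(L_-^\xi q,\,-L_+^\xi p-2\gamma q).$$
Replacing $\phi^2$ by $2$ is a relatively compact perturbation, and the resulting constant-coefficient operator has its spectrum in $\{\Re\lambda<0\}$. Hence $\lambda-L(\xi)$ is Fredholm of index zero for $\Re\lambda\geq0$. An eigenfunction satisfies
$$\lambda\langle L_+^\xi p,p\rangle_{L^2}+(\bar\lambda+2\gamma)\langle L_-^\xi q,q\rangle_{L^2}=0 .$$
The real part gives $L_-^\xi q=0$. If $\lambda\neq0$, then $p=0$ and hence $q=0$. If $\lambda=0$, then $q=0$ as well: in the only nontrivial case $b=0$, $\xi=0$, the function $q$ is a multiple of $\sech$, and $L_+p=-2\gamma q$ requires $q\perp\phi'$. So the only eigenfunction is $U'$, at $\lambda=0$ and $\xi=0$.

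The adjoint kernel is spanned by $(2\gamma L_-^{-1}\phi',\phi')$ in (a) and by $(\sech,0)$ in (b). Neither is orthogonal to $U'$, so the eigenvalue is algebraically simple and isolated. Since $DU'=(0,\phi')$, we obtain (a).

In (b) we have $\langle\psi,DU'\rangle=0$. The second component of the solution of $Lw_1=-DU'$ is $c\sech$, with $c=\|\phi'\|_{L^2}^2/(2\gamma\langle\sech,\phi'\rangle_{L^2})$. By~\eqref{eq:alpha},
$$\alpha=c\,\|\sech\|_{L^2}^2/\langle\sech,\phi'\rangle_{L^2}=16/(3\pi^2\gamma).$$
Moreover $g_2=(b_*q,0)$ vanishes at $U$, and $g_3=0$. Thus~\eqref{eq:V3} gives $\mu_0=0$ and $\mu_1=-\langle\psi,g_2'(U)w_1\rangle=-b_*\alpha$.

In (c) and (d), the first component of $U$ is a monotone heteroclinic orbit of a scalar equation. The associated Schr\"odinger operator $L_0$ is nonnegative, and $0$ is a simple isolated eigenvalue. Eliminating the second component reduces the inversion of $\lambda-L(\xi)$ to that of $L_0+|\xi|^2+z(\lambda)$, where
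$$z(\lambda)=\lambda(\lambda+\gamma)\quad\text{in (c)},\qquad z(\lambda)=\lambda\Big(1-\frac1{a_2(\lambda+a_1a_2)}\Big)\quad\text{in (d)}.$$
For $\Re\lambda\geq0$ the second factor has positive real part, so $z(\lambda)\notin(-\infty,0]$ unless $\lambda=0$. As $z'(0)>0$, the assumptions hold with $\alpha=1/z'(0)$.
\end{proof}

\section{Spectral and linear analysis}\label{sec:lin}
Write $x=(\zeta,y)\in\R\times\R^{n-1}$ and $\El=D\Delta+f'(U(\zeta))$. This operator is a bounded perturbation of a constant-coefficient generator. It generates a $C^0$-semigroup $S(t)$ on each $\Ha^m(\R^n)$, which preserves the Schwartz class. The Fourier transform in $y$ turns $\El$ into $L(\xi)$.

High frequencies are controlled by the next lemma, which is proved in Appendix~\ref{sec:app}. Damping estimates of this type are familiar from the stability theory of periodic waves~\cite{HJPR,RZ}.

\begin{Lemma}\label{lem:damp}
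\begin{itemize}
\item[(a)] For $\Re\lambda\geq0$ and $v$ in the domain of $\El$ we have, uniformly in $\lambda$,
\begin{align}\label{eq:res}
\|v\|_1\ls\|v\|_0+\|(\lambda-\El)v\|_1 .
\end{align}
The same holds for $L$ on the line.
\item[(b)] For $m\geq1$ we have $\|S(t)v\|_{m+1}\ls\|v\|_{m+1}+\sup_{t'\leq t}\|S(t')v\|_m$.
\item[(c)] Fix $K_0$ and let $\eps$ be small. If $u$ solves~\eqref{eq:main} with $\|u\|_{C^2}\leq K_0$ on $[0,t]$, then $\|u(t)\|_m\ls\|u_0\|_m+\eps^{-n/2}$ for each $m\geq1$.
\end{itemize}
\end{Lemma}

\subsection{Spectral analysis}
\begin{Lemma}\label{lem:spec}
There is $\xi_0>0$ such that the following holds.
\begin{itemize}
\item[(a)] For $|\xi|\leq\xi_0$, the eigenvalue $\lambda(\xi)$ satisfies $\lambda(\xi)\leq-\frac\alpha2|\xi|^{2s}$. Both $\lambda(\xi)$ and its spectral projection $\Pi(\xi)$ are smooth functions of $|\xi|^2$, the latter as an operator on $\Ha^1(\R)$ and as an operator $C_b^2(\R)\to L^\infty(\R)$. Moreover,
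$$|\langle\psi,v\rangle|\ls\sup_\zeta\eu^{-\theta|\zeta|}\big(|v|+|v'|+|v''|\big).$$
\item[(b)] For every profile $F$ with $\langle\psi,F\rangle=0$ there is a unique profile $w$ with $Lw=F$ and $\langle\psi,w\rangle=0$. It is localized if $F$ is.
\end{itemize}
\end{Lemma}

\begin{proof}
Since $L(\xi)-L=-|\xi|^2D$ is bounded, the claims on $\Ha^1$ follow from analytic perturbation theory. Let $\langle\zeta\rangle=(1+\zeta^2)^{1/2}$ and $\Ha^1_\vartheta=\eu^{\vartheta\langle\zeta\rangle}\Ha^1$. Conjugation with this weight adds
$$\vartheta D\big(2\langle\zeta\rangle'\partial_\zeta+\langle\zeta\rangle''+\vartheta(\langle\zeta\rangle')^2\big)$$
to $L(\xi)$, and $\|Dv'\|_1\ls\|v\|_1+\|Lv\|_1$. For small $|\vartheta|$ and $|\xi|$, and $\lambda$ on a small circle around $0$, a Neumann series therefore inverts $\lambda-L(\xi)$ on $\Ha^1_\vartheta$, smoothly in $|\xi|^2$. The spaces are nested, so these inverses are restrictions of one another.

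Integration over the circle shows that $\Pi(\xi)$ and the reduced resolvent $L^{-1}(1-\Pi(0))$ are bounded on $\Ha^1_{\pm\vartheta}$ for some $\vartheta>0$. By density, the range of $\Pi(\xi)$ on $\Ha^1_\vartheta$ is still spanned by $\Pi(\xi)U'\in\Ha^1\subset L^\infty$. This proves (a). It also shows that $\langle\psi,Lw\rangle=0$ for every profile $w$.

The matrices $f'(u_\pm)$ are invertible. Otherwise a kernel vector, multiplied by wide cutoff functions far from the origin, would give a singular Weyl sequence for $L$ at $0$. Subtracting from $w$ a profile with limits $f'(u_\pm)^{-1}F_\pm$, we may thus assume that $F$ is localized. Then $w=L^{-1}F$ lies in $\Ha^1_{-\vartheta}$ for small $\vartheta>0$. Estimate~\eqref{eq:res}, applied to difference quotients, gives successively $w\in\Ha^m$ for all $m$. By interpolation, each derivative of $w$ decays exponentially. Finally, two solutions differ by a localized element of $\ker L$, which gives uniqueness.
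\end{proof}

\subsection{Linear estimates}
Let $l=2n+2$, and define
$$\mathcal G(t)v=U'(\zeta)\,\eu^{-\alpha t(-\Delta_y)^s}\langle\psi,v(\cdot,y)\rangle .$$

\begin{Lemma}\label{lem:lin}
For $v\in C_c^\infty(\R^n)$ and $t\geq0$,
$$\|S(t)v-\mathcal G(t)v\|_{L^\infty}\ls(1+t)^{-1/s}\|v\|_{C^l},\qquad \|S(t)v\|_{L^\infty}\ls\|v\|_{C^l}.$$
\end{Lemma}

\begin{proof}
\emph{Step 1: stable modes.} Let $\mathcal P$ be the Fourier multiplier in $y$ with symbol $1_{|\xi|\leq\xi_0}\Pi(\xi)$. It is a bounded projection on $\Ha^1(\R^n)$ that commutes with $S(t)$. We claim that
\begin{align}\label{eq:apriori}
\|v\|_1\ls\|(\lambda-\El)v\|_1\qquad\text{for }\Re\lambda\geq0\text{ and }v\in\ker\mathcal P\cap\operatorname{dom}\El .
\end{align}
Put $F=(\lambda-\El)v$. We have $|\lambda|\|v\|_{-1}\ls\|v\|_1+\|F\|_1$ and $\|v\|_0^2\leq\|v\|_1\|v\|_{-1}$. Hence for large $|\lambda|$ the term $\|v\|_0$ in~\eqref{eq:res} can be absorbed.

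For bounded $\lambda$, split $v$ at $|\xi|=R$. The high-frequency part has $\Ha^0$-norm $\ls R^{-1}\|v\|_1$ and is absorbed if $R$ is large. For the remaining part, $(\lambda,\xi)$ ranges over a compact set. By Assumption~\ref{A2} and continuity, $(\lambda-L(\xi))^{-1}$ is bounded there for $|\xi|\geq\xi_0$, and so is its restriction to $\ker\Pi(\xi)$ for $|\xi|\leq\xi_0$. This proves~\eqref{eq:apriori}.

Boundary points of a spectrum are approximate eigenvalues. So the closed right half-plane lies in the resolvent set of $\El|_{\ker\mathcal P}$, and the resolvent is uniformly bounded there. By the Gearhart-Pr\"uss theorem~\cite[Thm.~V.1.11]{EN}, a $C^0$-semigroup on a Hilbert space with this property decays exponentially. Thus $\|S(t)(1-\mathcal P)v\|_1\ls\eu^{-\theta t}\|v\|_1$. In particular $S(t)$ is uniformly bounded on $\Ha^1$, and by Lemma~\ref{lem:damp}(b) on every $\Ha^m$, $m\geq1$.

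\emph{Step 2: critical modes.} Let $\chi$ be a smooth radial cutoff, equal to $1$ near $0$ and supported in $|\xi|<\xi_0$. Let $S_c(t)$ have the symbol $\chi(\xi)\eu^{t\lambda(\xi)}\Pi(\xi)$. By Step 1, $S(t)-S_c(t)$ decays exponentially on $\Ha^1$. It commutes with $\nabla_y$, so Sobolev embedding gives
\begin{align}\label{eq:Se}
\|(S(t)-S_c(t))v\|_{L^\infty}\ls\eu^{-\theta t}\|v\|_{n+1}.
\end{align}
For $t\geq1$, substitute $\xi=t^{-1/2s}\tilde\xi$ in the symbol of $S_c(t)-\mathcal G(t)$. By Lemma~\ref{lem:spec}(a) and Assumption~\ref{A3}, its $\tilde\xi$-derivatives up to order $n$ are $\ls t^{-1/s}\eu^{-\theta|\tilde\xi|^{2s}}$ as operators $C^2_b\to L^\infty$. Integration by parts bounds its kernel by $Ct^{-1/s}t^{-(n-1)/2s}\langle t^{-1/2s}y\rangle^{-n}$. Therefore
\begin{align}\label{eq:Sc}
\|(S_c(t)-\mathcal G(t))v\|_{L^\infty}\ls t^{-1/s}\|v\|_{C^2}.
\end{align}

\emph{Step 3: localization.} Let $v$ be supported in the ball $B_n(x')$. For a multi-index $a$, the function $w_a=(x-x')^aS(t)v$ solves
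$$(\partial_t-\El)w_a=-D\sum_j\big(2a_j\partial_jw_{a-e_j}-a_j(a_j-1)w_{a-2e_j}\big).$$
Induction on $|a|$ gives $\|w_a(t)\|_m\ls(1+t)^{|a|}\|v\|_{m+|a|}$. Taking $m=n$ and $|a|\leq n+1$, we obtain
\begin{align}\label{eq:loc}
|S(t)v(x)|+|\mathcal G(t)v(x)|\ls(1+t)^{n+1}\langle x-x'\rangle^{-n-1}\|v\|_{C^l}.
\end{align}
For $\mathcal G(t)$ this follows from the exponential decay of $U'$ and $\psi$, and the fact that the kernel of $\eu^{-\alpha t(-\Delta_y)^s}$ is a rescaled Schwartz function.

\emph{Step 4.} Fix $x$, and decompose a general $v$ with a lattice partition of unity subordinate to the balls $B_n(x')$, $x'\in\Z^n$. For $t\leq1$, summing~\eqref{eq:loc} proves the claim. For $t\geq1$, let $R=(1+t)^{n+2}$. By~\eqref{eq:loc}, the pieces with $|x'-x|\geq R$ contribute $\ls(1+t)^{-1}\|v\|_{C^l}$. The sum of the other pieces has $C^2$-norm $\ls\|v\|_{C^l}$ and $\Ha^{n+1}$-norm $\ls R^{n/2}\|v\|_{C^l}$, so~\eqref{eq:Se} and~\eqref{eq:Sc} apply to it. This proves the first estimate. The second follows because $\|\mathcal G(t)v\|_{L^\infty}\ls\|v\|_{C^2}$.
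\end{proof}

\section{Nonlinear dynamics: proof of Theorem~\ref{thm:main}}\label{sec:nonlin}
We first attach an approximate solution to an arbitrary weakly curved hypersurface, by the usual inner expansion (compare~\cite{dMS}). We then define a modulated hypersurface that jumps at the end of each time window. Finally we choose the jumps so that the remainder stays small.

\subsection{The effective law of motion}
Let $\Sigma\subset\T^n_\eps$ be a hypersurface, with normal coordinates $x=y+\zeta\nb(y)$, $y\in\Sigma$. Then
$$\Delta=\partial_\zeta^2+\tr\big(B(1+\zeta B)^{-1}\big)\partial_\zeta+\Delta_\zeta,$$
where $\Delta_\zeta$ is the Laplacian of the metric $\langle(1+\zeta B)\cdot,(1+\zeta B)\cdot\rangle$ on $\Sigma$. Give weight one to $\eps$, to $B$, and to each covariant derivative. A \emph{monomial} is a power of $\eps$ times a complete contraction of covariant derivatives of $B$. Taylor expansion yields
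\begin{align}\label{eq:Lap}
\Delta=\partial_\zeta^2+\kappa\partial_\zeta+\sum_{w\geq2}\Big((-\zeta)^{w-1}\tr B^w\,\partial_\zeta+\zeta^{w-2}\Delta^{(w)}\Big).
\end{align}
Here $\Delta^{(2)}=\Delta_\Sigma$, and $\Delta^{(w)}$ is a tangential operator that kills constants and raises the weight by $w$.

We look for $Q=U+U_1+\dots+U_{2s}$ and $\Ve=\Ve_1+\dots+\Ve_{2s}$ such that all terms of weight at most $2s$ cancel in
\begin{align}\label{eq:formal}
\Ve\,\partial_\zeta Q+D\Delta Q+f^\eps(Q).
\end{align}
Each $\Ve_w$ is a linear combination of monomials of weight $w$. Each $U_w$ is a sum of such monomials times profiles in $\zeta$, where the profile is localized unless the monomial is $\eps^w$.

At weight $w$ the condition reads $LU_w+\Ve_wU'+F_w=0$, with $F_w$ determined by the lower orders. The term $F_w$ has the form required of $U_w$, because the powers of $\zeta$ in~\eqref{eq:Lap} only multiply localized profiles. We set $\Ve_w=-\langle\psi,F_w\rangle$ and obtain $U_w$ from Lemma~\ref{lem:spec}(b), monomial by monomial. The limits $u^\eps_\pm$ of $Q$ as $\zeta\to\pm\infty$ are constants, and $f^\eps(u_\pm^\eps)=O(\eps^{2s+1})$.

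We have $F_1=\kappa DU'+\eps g_1(U)$. Thus for $s=1$,
$$\Ve_1=\eps\mu-\alpha\kappa .$$

Suppose that the front is symmetric, and call $v$ even or odd if $\mathsf Rv(-\zeta)=\pm v(\zeta)$. Then $L$ preserves parity, $U$ is even, and $U'$ is odd. Hence $\psi$ annihilates even profiles. By~\eqref{eq:sym},~\eqref{eq:Lap} and induction, $F_w$ and $U_w$ have parity $(-1)^w$, and
\begin{align}\label{eq:parity}
\Ve_w=0\qquad\text{for even }w .
\end{align}

Now let $s=2$. Then $\langle\psi,DU'\rangle=0$ and $g_1=0$, so $\Ve_1=\Ve_2=0$. Moreover $U_1=\kappa w_1$ with $Lw_1=-DU'$, and $U_2$ involves only the monomials $\kappa^2$, $|B|^2$ and $\eps^2$. We find
\begin{align}\label{eq:V3}
\begin{split}
\Ve_3=-\big\langle\psi,\ &D\big(\Delta_\Sigma\kappa\,w_1+\kappa U_2'-\zeta|B|^2U_1'+\zeta^2\tr B^3\,U'\big)+f''(U)[U_1,U_2]\\
&+\tfrac16f'''(U)[U_1,U_1,U_1]+\eps^2g_2'(U)U_1+\eps^3g_3(U)\big\rangle .
\end{split}
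\end{align}
The critical eigenfunction of $L(\xi)$ is $U'-|\xi|^2w_1+O(|\xi|^4)$. The terms of order $|\xi|^4$ in the eigenvalue equation give
\begin{align}\label{eq:alpha}
\alpha=-\langle\psi,Dw_1\rangle .
\end{align}
So~\eqref{eq:V3} with $\eps=1$ has the form of the right-hand side of~\eqref{eq:four}, and this defines $\mu_0,\mu_1,c_1,c_2,c_3$.

Write $\Vs_w$ for $\Ve_w$ with $\eps$ replaced by $1$, so that $\Ve_w[\eps^{-1}\Gamma]=\eps^w\Vs_w[\Gamma]$. In both cases $\Ve=\Ve_{2s-1}+\Ve_{2s}$, and $\Gamma_\tau$ moves with velocity $\Vs_{2s-1}$.

\subsection{The modulated interface}
Let $\mathcal A$ be the linearization of $\varphi\mapsto\Vs_{2s-1}[\Gamma_\tau^\varphi]$ at $\varphi=0$. Since $\kappa$ linearizes to $-(\Delta_\Gamma+|B|^2)$, we have $\mathcal A=-\alpha(-\Delta_\Gamma)^s+\text{lower-order terms}$. The equation $\partial_\tau^\circ\eta=\mathcal A\eta$ is therefore uniformly parabolic, with smooth coefficients independent of $\eps$. Its evolution operator satisfies the classical estimates~\cite{Eidelman}
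\begin{align}\label{eq:par}
\|\mathcal U(\tau,\tau')J\|_{C^j}\ls\min\big\{\|J\|_{C^j},\ (\tau-\tau')^{-j/2s}\|J\|_{L^\infty}\big\},\qquad 0\leq\tau'<\tau\leq\tau_* .
\end{align}
We define $h$ by
$$\partial_\tau^\circ h=\mathcal Ah+\Vs_{2s}[\Gamma_\tau],\qquad h(\cdot,0)=0 .$$
By~\eqref{eq:parity}, $h=0$ for a symmetric front.

Fix the parameters
$$\beta=\tfrac1{100}\min\{\nu,\nu_0-\nu\},\qquad\Lambda=\eps^{-\beta},\qquad T=\Lambda^{12},\qquad\ell=\Lambda^{16},\qquad\delta=\eps^{(\nu+\nu_0)/2}.$$
They satisfy
\begin{align}\label{eq:param}
\begin{gathered}
T^{-1/2s}\leq\Lambda^{-3},\qquad\eps\leq\eps^{\nu_0}\leq\Lambda^{-1}\delta,\qquad\Lambda^3\delta\leq\eps^\nu,\\
\eps\ell^2+\eps T+\Lambda^3\delta\ls\ell^{-2}.
\end{gathered}
\end{align}
Put $t_k=kT$, $\tau_k=\eps^{2s}t_k$ and $\rho_k=\delta/(k+1)$. We only consider $k$ with $\tau_k\leq\tau_*$, so $(k+1)T\ls\eps^{-2s}$. The $k$-th window is $I_k=[t_k,t_{k+1}]\cap[0,\tau_*\eps^{-2s}]$.

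Suppose that functions $J_i$ on $\Gamma_{\tau_i}$, $1\leq i\leq k$, are given with
\begin{align}\label{eq:J}
\eps^j\|\nabla^jJ_i\|_{L^\infty}\leq C_j\Lambda\rho_{i-1}T^{-j/2s}\qquad\text{for all }j\geq0 .
\end{align}
The constants $C_j$ are those produced in Step 2 of Section~\ref{sec:RG}. They depend only on the front and on the family $\Gamma_\tau$. For $t\in I_k$ and $\tau=\eps^{2s}t$, set
$$\eta=\sum_{i=1}^k\mathcal U(\tau,\tau_i)J_i,\qquad\varphi=\eps(h+\eta),\qquad\Sigma_t=\eps^{-1}\Gamma_\tau^\varphi .$$
Quantities of weight $w$ will be bounded by
$$\omega_w=\eps^w+\Lambda^2\delta\,e_w,\qquad e_w=T^{-w/2s}(k+1)^{-\min\{w/2s,1\}}.$$
We have $e_we_{w'}\leq e_{w+w'}$, $\eps\ls e_1$ and $T\eps^{2s+1}\ls\eps/(k+1)$. With~\eqref{eq:param} this gives
\begin{align}\label{eq:omega}
\omega_w\omega_{w'}\ls\omega_{w+w'},\qquad\omega_1\ls\Lambda^{-1}\delta,\qquad T\omega_{2s+1}\ls\Lambda^{-1}\rho_k .
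\end{align}

\begin{Lemma}\label{lem:geom}
On $I_k$ we have $\|\eta\|_{L^\infty}\ls\Lambda^2\delta$. For each $j\geq0$, the shape operator $B$ and the normal velocity $V$ of $\Sigma_t$ satisfy
$$|\nabla^jB|\ls\omega_{j+1},\qquad|\nabla^jV|\ls\omega_{2s-1+j},\qquad|\nabla^j(V-\Ve[\Sigma_t])|\ls\omega_{2s+1}.$$
\end{Lemma}

\begin{proof}
We use the first bound of~\eqref{eq:par} for $i=k$ and the second for $i<k$. Together with~\eqref{eq:J}, they give
\begin{align}\label{eq:eta}
\eps^j\|\nabla^j\eta\|_{L^\infty}\ls\Lambda\delta\,T^{-j/2s}\sum_{i=1}^k\frac1{i\,(k+1-i)^{j/2s}}\ls\Lambda\delta\,e_j\log(k+2)\ls\Lambda^2\delta\,e_j .
\end{align}
Hence
\begin{align}\label{eq:phi}
|\varphi|\ls\omega_1,\qquad\eps^{j-1}|\nabla^j\varphi|\ls\omega_j\quad(j\geq1).
\end{align}

Let $\mathcal F_w$ be the class of finite sums of expressions on $\Gamma_\tau$ of the form
$$c(X,\tau,\eps,\varphi,\nabla\varphi)\,\nabla^{j_1}\varphi\cdots\nabla^{j_r}\varphi,\qquad r\geq0,\quad j_i\geq2,\quad\sum_i(j_i-1)\leq w,$$
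with smooth $c$. By~\eqref{eq:phi} and~\eqref{eq:omega}, $\eps^w$ times such an expression is $O(\omega_{w+r})$. Expanding $c$ in $(\varphi,\nabla\varphi)$ gains a factor $\omega_1$ per order. Thus, if $F\in\mathcal F_w$ vanishes to order $r\in\{0,1,2\}$ at $\varphi\equiv0$, then
\begin{align}\label{eq:F}
\eps^w|F|\ls\omega_{w+r}.
\end{align}
The shape operator of the graph $\Gamma_\tau^\varphi$ belongs to $\mathcal F_1$. The covariant derivative of $\Gamma^\varphi_\tau$ maps $\mathcal F_w$ to $\mathcal F_{w+1}$ and preserves the order of vanishing. After rescaling,~\eqref{eq:F} gives the bound for $B$.

Let $\nb^\varphi$ be the normal of $\Gamma^\varphi_\tau$. Its velocity in the slow variables is
$$V^\varphi=\big(\Vs_{2s-1}[\Gamma_\tau]+\mathcal A\varphi+\eps\Vs_{2s}[\Gamma_\tau]\big)\,\nb\cdot\nb^\varphi-\varphi\,\nabla\Vs_{2s-1}[\Gamma_\tau]\cdot\nb^\varphi\in\mathcal F_{2s-1},$$
and $V=\eps^{2s-1}V^\varphi$. This gives the bound for $V$. Both $\nb\cdot\nb^\varphi-1$ and the last term of $V^\varphi$ vanish to second order. By the definition of $\mathcal A$,
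$$V^\varphi-\Vs_{2s-1}[\Gamma_\tau^\varphi]-\eps\Vs_{2s}[\Gamma^\varphi_\tau]=F'+\eps F'',$$
where $F'\in\mathcal F_{2s-1}$ vanishes to second order and $F''\in\mathcal F_{2s}$ to first order. Multiply by $\eps^{2s-1}$ and apply~\eqref{eq:F} to $F'$, $F''$ and their derivatives.
\end{proof}

From now on $\zeta=\zeta(x,t)$ is the signed distance to $\Sigma_t$. This hypersurface is a graph of bounded height over $\eps^{-1}\Gamma_\tau$, and its slope and curvature are $O(\ell^{-2})$. Normal coordinates are therefore valid for $|\zeta|\leq10\ell$. Let $\chi$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Define
$$A=u_\pm^\eps+\chi(\zeta/\ell)\,(Q-u_\pm^\eps)\quad\text{for }\pm\zeta\geq0,\qquad\mathcal R=A_t-D\Delta A-f^\eps(A),$$
where $Q$ is the function of Section~4.1 attached to $\Sigma_t$.

For any moving hypersurface with normal velocity $V$, and any function $A$ written in normal coordinates,
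\begin{align}\label{eq:dt}
A_t=-V\partial_\zeta A+\partial_t^\circ A+\zeta\big((1+\zeta B)^{-1}\nabla V\big)\cdot\nabla_yA .
\end{align}
The metric evolves with rate $2VB$, and $\partial^\circ_tB=-\nabla^2V-VB^2$. Consequently:
\begin{align}\label{eq:mono}
\begin{gathered}
\text{if $\mathsf m$ is a monomial of weight $w$, then $\partial_t^\circ\mathsf m$ is a sum of contractions}\\
\text{of $\nabla^jV$, $0\leq j\leq w+1$, with curvature terms of weight $w+1-j$.}
\end{gathered}
\end{align}

\begin{Lemma}\label{lem:approx}
The following holds on $I_k$.
\begin{itemize}
\item[(a)] $\|A\|_{C^j}\ls1$ for each $j$, and $\|A-U(\zeta)\|_{L^\infty}\ls\Lambda^{-1}\delta$.
\item[(b)] $\|\mathcal R\|_{C^l}\ls\rho_k/(\Lambda T)$.
\item[(c)] For each $x_0$ there is a time-independent affine function $\zeta_0$ with $|\nabla\zeta_0|=1$ such that
$$\|A-U(\zeta_0)\|_{C^l(B_{2\ell}(x_0))}+\|U'(\zeta)-U'(\zeta_0)\|_{L^\infty(B_{2\ell}(x_0))}\ls\ell^{-1}.$$
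\end{itemize}
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:geom}, a monomial of weight $w$ and its derivatives are $O(\omega_w)$. Also, $\eu^{-\theta\ell}$ is smaller than any power of $\eps$. This gives (a).

For $|\zeta|\geq\ell$, we have $A=u_\pm^\eps$ up to exponentially small terms, so $\mathcal R=O(\eps^{2s+1})$ together with its derivatives. For $|\zeta|\leq\ell$, formula~\eqref{eq:dt} gives
$$\mathcal R=(\Ve-V)\partial_\zeta Q+\partial^\circ_tQ+\zeta\big((1+\zeta B)^{-1}\nabla V\big)\cdot\nabla_yQ-\big[\Ve\,\partial_\zeta Q+D\Delta Q+f^\eps(Q)\big].$$
The first three terms are $O(\omega_{2s+1})$ in $C^l$, by Lemma~\ref{lem:geom} and~\eqref{eq:mono}. The bracket is~\eqref{eq:formal}. It consists of Taylor remainders of weight at least $2s+1$, in which powers of $\zeta$ multiply localized profiles. So it is $O(\omega_{2s+1})$ in $C^l$ too, and~\eqref{eq:omega} gives (b).

During $I_k$ the hypersurface $\Sigma_t$ moves by less than $1$. If $\pm\zeta(x_0,t_k)\geq5\ell$, then $A=u_\pm^\eps$ on $B_{2\ell}(x_0)$, and any affine $\zeta_0$ of unit slope with $\zeta_0(x_0)=\pm5\ell$ satisfies (c). Otherwise, let $X_0\in\Gamma_{\tau_k}$ be nearest to $\eps x_0$, and put
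$$\zeta_0(x)=\nb(X_0)\cdot(x-X_0/\eps)-h(X_0,\tau_k).$$
By~\eqref{eq:eta}, in $B_{10\ell}(x_0)$ the hypersurface $\Sigma_t$ is a graph over $\{\zeta_0=0\}$ with $C^{l+2}$-norm $\ls\eps\ell^2+\eps T+\Lambda^2\delta\ls\ell^{-2}$. Its normal coordinates then differ from the flat ones by $O(\ell^{-1})$ in $C^l(B_{2\ell}(x_0))$. Since $A=U(\zeta)+O(\omega_1)$ in $C^l$ there, (c) follows.
\end{proof}

\subsection{Renormalization}\label{sec:RG}
Choose an integer $M_0>(l+1)(n+5)/\beta$, and let $M=M_0+n+1$. Choose $K_0\geq K$ such that $\|A\|_{C^2}\leq K_0-1$ in Lemma~\ref{lem:approx}. Set $z=u-A$ on $I_k$.

As long as $\|u\|_{C^2}\leq K_0$, Lemma~\ref{lem:damp}(c) and Sobolev embedding give $\|z\|_{C^{M_0}}\ls\eps^{-n/2}$. For small $\eps$ we also have $\rho_k\geq\eps^5$. The interpolation inequality $\|z\|_{C^{l+1}}\ls\|z\|_{L^\infty}^{1-(l+1)/M_0}\|z\|_{C^{M_0}}^{(l+1)/M_0}$ then shows, for small $\eps$, that
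\begin{align}\label{eq:interp}
\rho\geq\rho_k\ \text{ and }\ \|z\|_{L^\infty}\leq\rho\quad\Longrightarrow\quad\|z\|_{C^{l+1}}\leq\Lambda\rho .
\end{align}

We prove the following statement by induction on $k$.

\medskip\noindent
$(\mathrm H_k)$ \emph{The solution exists on $[0,t_k]$ with $\|u\|_{C^2}\leq K_0$. There are $J_1,\dots,J_k$ obeying~\eqref{eq:J} such that the remainder on $I_k$ satisfies $\|z(t_k)\|_{L^\infty}\leq\rho_k$.}

\medskip\noindent
Since $\Sigma_0=\eps^{-1}\Gamma_0$, we have $\|z(0)\|_{L^\infty}\ls\eps^{\nu_0}+\Lambda^{-1}\delta\ls\Lambda^{-1}\delta$. So $(\mathrm H_0)$ holds for small $\eps$. Assume $(\mathrm H_k)$.

\medskip
\emph{Step 1: the frozen problem.} Consider a subinterval of $I_k$, starting at $t_k$, on which
\begin{align}\label{eq:boot}
\|u\|_{C^2}\leq K_0,\qquad\|z\|_{L^\infty}\leq\Lambda^2\rho_k .
\end{align}
By~\eqref{eq:interp}, $\|z\|_{C^{l+1}}\leq\Lambda^3\rho_k$ there, and $\|z(t_k)\|_{C^{l+1}}\leq\Lambda\rho_k$.

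Fix $x_0$, and take $\zeta_0$ from Lemma~\ref{lem:approx}(c). Let $\chi_0=\chi(|x-x_0|/\ell)$, and regard $v=\chi_0z$ as a function on $\R^n$. It satisfies $v_t=D\Delta v+f'(U(\zeta_0))v+E$, where
$$E=-D[\Delta,\chi_0]z+\chi_0\big(f^\eps(A+z)-f^\eps(A)-f'(U(\zeta_0))z-\mathcal R\big).$$
By Lemma~\ref{lem:approx} and~\eqref{eq:param},
$$\|E\|_{C^l}\ls\big(\ell^{-1}+\eps+\|z\|_{C^l}\big)\|z\|_{C^{l+1}}+\|\mathcal R\|_{C^l}\ls\frac{\Lambda^3\rho_k}{\ell}+\frac{\rho_k}{\Lambda T}\ls\frac{\rho_k}{\Lambda T}.$$
In Euclidean coordinates $(\zeta_0,y)$ the linear part is $\El$. Duhamel's formula and Lemma~\ref{lem:lin} give
\begin{align}\label{eq:window}
\|v(t)-\mathcal G(t-t_k)v(t_k)\|_{L^\infty}\ls(1+t-t_k)^{-1/s}\Lambda\rho_k+\Lambda^{-1}\rho_k .
\end{align}
As $x_0$ is arbitrary, $\|z(t)\|_{L^\infty}\ls\Lambda\rho_k$. Moreover $\|u\|_{C^2}\leq K_0-1+\Lambda^3\delta$. For small $\eps$, both inequalities in~\eqref{eq:boot} are thus strict. By continuity and Lemma~\ref{lem:damp}(c), the solution exists and satisfies~\eqref{eq:boot} on all of $I_k$.

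\medskip
\emph{Step 2: the update.} Suppose that $\tau_{k+1}\leq\tau_*$. Denote by $z^-$, $A^-$ and $\zeta$ the values at the right endpoint of $I_k$. Define
$$\iota_{x_0}=\eu^{-\alpha T(-\Delta_y)^s}\langle\psi,v(\cdot,y,t_k)\rangle,$$
viewed as a function of $x$ that does not depend on $\zeta_0$. Since $\|z(t_k)\|_{C^2}\leq\Lambda\rho_k$, we have $\|\nabla^j\iota_{x_0}\|_{L^\infty}\ls\Lambda\rho_kT^{-j/2s}$ for all $j$. By~\eqref{eq:window} and Lemma~\ref{lem:approx}(c),
$$|z^--U'(\zeta)\iota_{x_0}|\ls\Lambda^{-1}\rho_k\qquad\text{on }B_\ell(x_0).$$

Take a partition of unity $(\chi_i)$ on $\T^n_\eps$ subordinate to balls $B_\ell(x_i)$ with bounded overlap, such that $|\nabla^j\chi_i|\ls\ell^{-j}$. Put $\iota=\sum_i\chi_i\iota_{x_i}$. Because $\ell\geq T$,
\begin{align}\label{eq:iota}
\|z^--U'(\zeta)\iota\|_{L^\infty}\ls\Lambda^{-1}\rho_k,\qquad\|\nabla^j\iota\|_{L^\infty}\ls\Lambda\rho_kT^{-j/2s}.
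\end{align}
We define
$$J_{k+1}(X)=-\iota(X/\eps),\qquad X\in\Gamma_{\tau_{k+1}} .$$
It satisfies~\eqref{eq:J}. The constants come only from $\psi$, the kernel of $\eu^{-\alpha(-\Delta_y)^s}$, the cutoffs, and the geometry of $\Gamma_\tau$. In particular they do not involve the constants of earlier updates.

\medskip
\emph{Step 3: the new remainder.} At time $t_{k+1}$, let $\Sigma^\vartheta$, $\vartheta\in[0,1]$, be the hypersurface obtained by replacing $\eta$ with $\eta+\vartheta J_{k+1}$. Let $A^\vartheta$ and $\zeta^\vartheta$ be the associated functions. Then $A^0=A^-$, and $A^1$ is the approximate solution at the start of $I_{k+1}$. By~\eqref{eq:J}, the bounds~\eqref{eq:phi} hold along this family, and so does the curvature bound of Lemma~\ref{lem:geom}.

With respect to $\vartheta$, the normal velocity of $\Sigma^\vartheta$ is $V^\vartheta=J_{k+1}\,\nb\cdot\nb^\varphi$. Hence
$$\|V^\vartheta\|_{L^\infty}\ls\Lambda\rho_k,\qquad\|\nabla V^\vartheta\|_{C^{2s}}\ls(T^{-1/2s}+\omega_1)\Lambda\rho_k\ls\Lambda^{-2}\rho_k .$$
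Applying~\eqref{eq:dt} and~\eqref{eq:mono} with $\vartheta$ as time, we obtain
$$\partial_\vartheta A^\vartheta=-V^\vartheta U'(\zeta^\vartheta)+O(\Lambda^{-2}\rho_k)\qquad\text{for }|\zeta^\vartheta|\leq2\ell .$$
At a point $x$ of this tube,~\eqref{eq:iota} gives $|V^\vartheta+\iota(x)|\ls\langle\zeta^\vartheta\rangle\Lambda^{-2}\rho_k$. Outside the tube, $\partial_\vartheta A^\vartheta=0$ and $U'(\zeta^\vartheta)$ is exponentially small. Furthermore $|\zeta^\vartheta-\zeta|\ls\Lambda\rho_k$ everywhere. Since $U'$ decays exponentially, integration in $\vartheta$ yields
$$\|A^1-A^--U'(\zeta)\iota\|_{L^\infty}\ls\Lambda^{-2}\rho_k .$$
By~\eqref{eq:iota}, the new remainder $z^--(A^1-A^-)$ is $O(\Lambda^{-1}\rho_k)$ in $L^\infty$. For small $\eps$ this is at most $\rho_k/2\leq\rho_{k+1}$. So $(\mathrm H_{k+1})$ holds. All smallness conditions on $\eps$ are independent of $k$, and the induction is complete.

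\medskip
\emph{Step 4: conclusion.} The solution exists on $[0,\tau_*\eps^{-2s}]$. By~\eqref{eq:boot} and Lemma~\ref{lem:approx}(a), $\|u-U(\zeta)\|_{L^\infty}\ls\Lambda^2\delta$. The hypersurfaces $\Sigma_t$ and $\eps^{-1}\Gamma_\tau^{\eps h}$ are normal graphs over $\eps^{-1}\Gamma_\tau$ whose heights differ by $\eta$. Their signed distances thus differ by at most $\|\eta\|_{L^\infty}\ls\Lambda^2\delta$. Since $\Lambda^3\delta\leq\eps^\nu$, estimate~\eqref{eq:result} follows for small $\eps$. This proves Theorem~\ref{thm:main}.\qed

\appendix
\section{Damping estimates}\label{sec:app}
We work on $\R$, $\R^n$ or $\T^n_\eps$, and write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$. Let $w(x,t)$ satisfy $|w|+|\nabla w|+|w_t|\leq K_1$, and let
$$v_t=D\Delta v+f'(w)v+R .$$
We construct quadratic forms $\mathcal E_t$, equivalent to $\|\cdot\|_1^2$ and independent of $t$ if $w$ is, such that
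\begin{align}\label{eq:E}
\frac{\mathrm d}{\mathrm dt}\mathcal E_t(v)\leq-\theta\,\mathcal E_t(v)+C\|v\|_0^2+C\|R\|_1^2 .
\end{align}
The constants depend only on $K_1$, $D$ and $f$. We compute with smooth $v$; the general case follows by density.

\emph{Class} (P). Take $\mathcal E=\|v\|_{H^1}^2$. We have $\frac{\mathrm d}{\mathrm dt}\|v\|^2\leq C\|v\|^2+\|R\|^2$ and
$$\frac{\mathrm d}{\mathrm dt}\|\nabla v\|^2\leq-\theta\|\nabla^2v_1\|^2-\theta\|\nabla v_2\|^2+C\big(\|\nabla v_1\|+\|v\|+\|\nabla R\|\big)\|\nabla v\| .$$
The bound $\|\nabla v_1\|^2\leq\|v_1\|\|\Delta v_1\|$ and Young's inequality give~\eqref{eq:E}.

\emph{Class} (S). Here $v_t=D(\Delta v-W''(w)v)-\gamma v+R$. Let $\mathcal E^0_t=\|\nabla v\|^2+\langle W''(w)v,v\rangle$. As $D$ is skew-symmetric,
$$\frac{\mathrm d}{\mathrm dt}\mathcal E^0_t\leq-2\gamma\,\mathcal E_t^0+C\|v\|^2+C\|v\|_1\|R\|_1,\qquad\frac{\mathrm d}{\mathrm dt}\|v\|^2\leq C\|v\|^2+\|R\|^2 .$$
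Take $\mathcal E_t=\mathcal E^0_t+C_0\|v\|^2$ with $C_0$ large.

\emph{Class} (W). The form $e(v)=\|\nabla v_1\|^2+\|v_2\|^2+\gamma\langle v_1,v_2\rangle+\gamma^2\|v_1\|^2$ is equivalent to $\|v\|_0^2$. Along the free damped wave equation its derivative is
$$-\gamma\big(\|\nabla v_1\|^2+\|v_2\|^2\big)+\gamma^2\langle v_1,v_2\rangle .$$
Take $\mathcal E=\sum_{|a|\leq1}e(\partial^av)$. The potential term is a forcing of $\Ha^1$-norm $\ls\|v_1\|_{H^1}\ls\|v\|_0$, and~\eqref{eq:E} follows.

\begin{proof}[Proof of Lemma~\ref{lem:damp}]
For (a), apply~\eqref{eq:E} with $w=U$ to the real and imaginary parts of $\eu^{\lambda t}v$. At $t=0$ this gives
$$(2\Re\lambda+\theta)\,\mathcal E(v)\leq C\|v\|_0^2+C\|(\lambda-\El)v\|_1^2 .$$

For (b), apply~\eqref{eq:E} to $\partial^aS(t)v$ with $|a|\leq m$. The forcing is the commutator $[\partial^a,f'(U)]S(t)v$, whose $\Ha^1$-norm is $\ls\|S(t)v\|_m$. Gr\"onwall's inequality gives the claim.

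For (c), the case $m=1$ follows from the $C^2$-bound, since $\T^n_\eps$ has volume $\eps^{-n}$. That bound also controls $u_t$, so we may take $w=u$. For $1\leq|a|\leq m$, the function $v=\partial^au$ has the forcing
$$R=(f^\eps-f)'(u)v+R_a,\qquad R_a=\partial^a\big(f^\eps(u)\big)-(f^\eps)'(u)\partial^au .$$
The first term has $\Ha^1$-norm $\ls\eps\|v\|_1$ and is absorbed for small $\eps$. Each term of $R_a$ and $\nabla R_a$ is a product of at least two derivatives of $u$, of total order at most $m+1$, with a bounded coefficient. In case (W), only the second component of $R_a$ is nonzero. Moser's product estimate applied to $\nabla u$ gives $\|R_a\|_1\ls\|u\|_m$. By~\eqref{eq:E},
$$\|u(t)\|_{m+1}\ls\|u_0\|_{m+1}+\sup_{t'\leq t}\|u(t')\|_m ,$$
and (c) follows by induction on $m$.
\end{proof}

\end{document}
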